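\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{ltheorem}{Liouville's Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\CO}{\mathrm{CO}_+(n)}
\newcommand{\SO}{\mathrm{SO}(n)}
\newcommand{\Om}{\mathrm{O}_-(n)}
\newcommand{\Mob}{\textup{M\"ob}_+}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
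\DeclareMathOperator{\Ex}{Ex}

\begin{document}

\title[Sharp stability of the M\"obius group on domains]{Sharp quantitative stability of the M\"obius group\\ among arbitrary Sobolev maps on domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conformal counterpart of the geometric rigidity estimate of Friesecke, James and M\"uller. For every Sobolev map on a domain of $\R^n$, $n\geq3$, the $L^p$-distance of the gradient from the cone of conformal matrices controls linearly its interior $L^p$-distance from the gradient of a single M\"obius map. This holds if and only if $p>n/2$, and it needs no assumption on the distortion, the degree, the boundary values or the size of the map. Up to the boundary of a Lipschitz domain the estimate holds with the weak-$L^{n/2}$ distance on the left, which is again optimal. Earlier estimates on domains concerned maps of uniformly small distortion (Reshetnyak) or compact parts of the cone away from its vertex (Faraco and Zhong). The case $p=n$ yields a stronger form of the stability theorem of Guerra, Lamy and Zemas for sphere-valued maps.
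\end{abstract}

\maketitle

\section{Introduction}

Two classical results carry Liouville's name: a map whose gradient is everywhere a rotation is a rigid motion, and in dimension $n\geq3$ a map whose gradient is everywhere conformal is a M\"obius transformation. The first has a definitive quantitative form, due to Friesecke, James and M\"uller \cite{FJM}, on which much of the variational theory of thin elastic bodies rests. The purpose of this paper is to prove the corresponding form of the second.

Let $n\geq 3$ throughout, and set
\[
\CO:=\{\lambda R:\ \lambda\geq0,\ R\in\SO\}\,,\qquad d(A):=\dist(A;\CO)\,.
\]
We write $\M$ for the set consisting of the orientation-preserving M\"obius transformations of $\R^n\cup\{\infty\}$ and of the constant maps into $\R^n$, see Subsection \ref{subs:mobius}. The following version of the exact statement is due to Gehring and Reshetnyak, cf.\ \cite[Theorem 5.1.1]{IMbook}.

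\begin{ltheorem}
Let $\Omega\subset\R^n$ be a domain. If $u\in W^{1,n}_{\rm loc}(\Omega;\R^n)$ and $d(\n u)=0$ a.e., then $u$ is the restriction of an element of $\M$.
\end{ltheorem}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $n/2<p<\infty$, and let $\Omega'\Subset\Omega\subset\R^n$ be bounded domains. Then every $u\in W^{1,p}(\Omega;\R^n)$ satisfies
\begin{equation}\label{eq:main}
\inf_{\phi\in\M}\int_{\Omega'}|\n u-\n\phi|^p\leq C\int_\Omega\dist^p(\n u;\CO)\,,
\end{equation}
where $C$ depends only on $n$, $p$ and an upper bound for $\diam\Omega'/\dist(\Omega';\partial\Omega)$. For $1\leq p\leq n/2$ there is no such constant.
\end{theorem}

In contrast with the isometric case, one cannot take $\Omega'=\Omega$, because a map may follow different M\"obius transformations near different boundary points, each having a pole nearby. The gradient of an inversion belongs to the weak Lebesgue space $L^{n/2,\infty}$, and this is exactly the space in which a global estimate survives.

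\begin{theorem}\label{thm:global}
Let $n\geq3$ and $n/2<p<\infty$, and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. There is $C=C(p,\Omega)$ such that every $u\in W^{1,p}(\Omega;\R^n)$ satisfies
\begin{equation}\label{eq:global}
\inf_{\phi\in\M}\|\n u-\n\phi\|_{L^{n/2,\infty}(\Omega)}\leq C\,\|\dist(\n u;\CO)\|_{L^p(\Omega)}\,.
\end{equation}
\end{theorem}

Being local, Theorem \ref{thm:main} also applies to sphere-valued maps. For $u\colon\S^n\to\S^n$ we compute $d(\n_Tu)$ in positively oriented orthonormal frames of $T_x\S^n$ and $T_{u(x)}\S^n$.

\begin{corollary}\label{cor:sphere}
Let $n\geq3$. Every $u\in W^{1,n}(\S^n;\S^n)$ of degree one satisfies
\begin{equation}\label{eq:sphere}
\inf_{\phi\in\Mob(\S^n)}\int_{\S^n}|\n_Tu-\n_T\phi|^n\leq C_n\int_{\S^n}d(\n_Tu)^n\,.
\end{equation}
\end{corollary}

Guerra, Lamy and Zemas \cite{GLZ1} proved \eqref{eq:sphere} with the right-hand side replaced by the deficit $\delta_n(u):=\fint_{\S^n}(|\n_Tu|^2/n)^{n/2}-1$. One always has $\int d(\n_Tu)^n\leq C\delta_n(u)$, see \eqref{eq:det}. For a generic smooth perturbation of the identity of size $t$, the deficit is of order $t^2$, whereas both sides of \eqref{eq:sphere} are of order $t^n$.

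\begin{remark}[Sharpness]\label{rem:sharp}
Since $d(\n u)\leq|\n u-\n\phi|$ for all $\phi\in\M$, the two sides of \eqref{eq:main} are equivalent up to the change of domain. In \eqref{eq:global} the space $L^{n/2,\infty}$ cannot be replaced by $L^{n/2}$, even if $\Omega$ is a ball and $p=\infty$. This, and the failure of \eqref{eq:main} for $p\leq n/2$, are shown in Appendix \ref{app}. In particular, the quadratic estimate holds for $n=3$ and in no higher dimension.
\end{remark}

\begin{remark}[Qualitative consequences]
The infimum in \eqref{eq:main} is attained, so Liouville's Theorem holds in $W^{1,p}$ for $p>n/2$. More generally, if $d(\n u_k)\to0$ in $L^p(\Omega)$ and $(\n u_k)$ is bounded in $L^1$ on a single ball, then a subsequence of $(\n u_k)$ converges strongly in $L^p_{\rm loc}(\Omega)$ to the gradient of an element of $\M$.
\end{remark}

The stability of Liouville's Theorem was studied systematically by Reshetnyak \cite{Res}. He obtained estimates of order $K-1$ for $K$-quasiregular maps with $K$ close to $1$; see \cite{Zhang} for a recent treatment and extensions. The result closest to ours is that of Faraco and Zhong \cite{FZ}, who proved \eqref{eq:main} for $p=2$ with $\CO$ replaced by a compact $\SO$-invariant subset not containing $0$. Borken \cite{Borken} has recently characterized the compact submanifolds of matrices which satisfy a rigidity estimate with affine comparison maps. On the whole sphere, sharp estimates were obtained in \cite{BMS,LZ,GLZ1,GLZ2}. These use the degree or the enclosed volume, together with spherical harmonics, none of which is available on a domain.

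For the full cone there is a substantial qualitative theory. Iwaniec and Martin \cite{IM} proved Liouville's Theorem in $W^{1,n/2}$ for even $n$, showed that it fails below this exponent, and conjectured the same threshold for odd $n$. Exponents close to $n$ were treated by Iwaniec \cite{Iw92}. The corresponding statements for weakly convergent sequences are due to M\"uller, \v Sver\'ak and Yan \cite{MSY} for even $n$, and to Yan and Zhou \cite{Yan,YZ} for exponents close to $n$. We need such a statement for all $n$ and all exponents above $n/2$, so we prove it along the way. We do not address the qualitative problem at $p=n/2$.

\subsection*{Sketch of proof.}
The cone is unbounded and singular at its vertex, and nothing prevents $\n u$ from being much larger on $\Omega$ than on $\Omega'$. Thus there is no fixed map around which to linearize. We work instead with the excess
\[
\Ex(B):=\inf\big\{\|\n u-\n\phi\|_{L^p(B)}:\ \phi\in\M\text{ has no pole in }2B\big\}
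\]
on all balls simultaneously, and we show that, for every $\e>0$,
\begin{equation}\label{eq:decay}
\Ex(\tfrac14B)\leq\e\Ex(B)+C_\e\|d(\n u)\|_{L^p(B)}\,.
\end{equation}
The point is that \eqref{eq:decay} requires no smallness. If the best M\"obius map is much larger than the excess, we linearize around it. Otherwise we normalize the excess and use compactness. This gives \eqref{eq:decay} with $L^1$ on the left, and the sharp maximal function upgrades $L^1$ to $L^p$. A patching lemma for M\"obius maps then allows us to absorb the term $\e\Ex(B)$. Gaining integrability from oscillation bounds at all scales is an idea found in \cite{Res,Iw83,Borken}, and the absorption follows Simon \cite{Simon}. Theorem \ref{thm:global} comes from a second absorption argument at the boundary, in which the position of the pole is corrected from one scale to the next.

For $p\leq n$ the compactness is needed at an exponent $q<n$, where the Jacobian is not integrable. To obtain it we truncate the gradient at a decreasing sequence of levels, by solving many scalar obstacle problems. Each of them lowers the Dirichlet energy by an explicit amount. Together with the vanishing of the integral of the Jacobian at every level, this gives coercivity exactly for $q>n/2$. The use of an obstacle problem in place of a Calder\'on--Zygmund decomposition is borrowed from Ouyang, Spector and Stockdale \cite{OSS}. It goes back to Brezis and Strauss \cite{BS}, and it also underlies the recent computation of the norm of the Beurling--Ahlfors transform \cite{BA}.

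\subsection*{Plan of the paper.}
Section \ref{sec:prelim} contains comparison lemmas for M\"obius maps and the classical results that we use. Coercivity and compactness are established in Section \ref{sec:coercive}. Estimate \eqref{eq:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:global} and Corollary \ref{cor:sphere} in Section \ref{sec:global}. The counterexamples are in Appendix \ref{app}.

\subsection*{Notation}
Matrices carry the Hilbert--Schmidt product $A:B$ and norm $|A|$. We write $\E A$ for the symmetric trace-free part of $A$, and $\Om$ for the set of orthogonal matrices of determinant $-1$. Balls are open, $B_r:=B_r(0)$, and $sB$ is the ball concentric with $B$ whose radius is $s$ times that of $B$. We abbreviate
\[
[H]_U:=\|H\|_{L^{n/2,\infty}(U)}=\sup_{s>0}s\,|\{x\in U:|H(x)|>s\}|^{2/n}\,.
\]
This quantity satisfies the triangle inequality up to a factor $2$, its power $n/2$ is subadditive in $U$, and for $p\geq n/2$
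\[
c\,|U|^{\frac2n-1}\|H\|_{L^1(U)}\leq[H]_U\leq|U|^{\frac2n-\frac1p}\|H\|_{L^p(U)}\,.
\]
Unless otherwise stated, the constants $c,C>0$ depend only on $n$ and on the exponents involved. We write $X\sim Y$ if $cX\leq Y\leq CX$.

\section{Geometry of M\"obius maps and classical tools}\label{sec:prelim}

\subsection{M\"obius maps}\label{subs:mobius}
The elements of $\M$ are the maps
\[
\phi(x)=b+Ax\qquad\text{and}\qquad\phi(x)=b+\lambda Q\frac{x-a}{|x-a|^2}\,,
\]
with $a,b\in\R^n$, $A\in\CO$, $\lambda>0$ and $Q\in\Om$. In the first case we set $a_\phi:=\infty$ and $\ell_\phi:=1$. In the second we set $a_\phi:=a$ and $\ell_\phi(x):=|x-a|/(1+|a|)$. We call $a_\phi$ the \emph{pole} of $\phi$, and write $\M(U):=\{\phi\in\M:a_\phi\notin U\}$.

The function $\ell_\phi$ depends continuously on $a_\phi\in\R^n\cup\{\infty\}$, and $\ell_\phi(x)\leq1+|x|$. By differentiation, $\ell_\phi^4\n\phi$ is a polynomial of degree at most $2$, and
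\[
|\n\phi|=m_\phi\,\ell_\phi^{-2}\qquad\text{for a constant }m_\phi\geq0\,.
\]
The explicit formulas also show that, if $(m_{\phi_k})$ is bounded, then a subsequence of $(\n\phi_k)$ converges a.e.\ to the gradient of an element of $\M$. By \eqref{eq:size} below and Fatou's lemma, the infimum in \eqref{eq:main} is therefore attained for every $p\geq1$.

\begin{lemma}\label{lem:compare}
Let $B\subset B_\Lambda$ be a ball of radius at least $1/\Lambda$, let $\phi,\psi\in\M$, and set $e:=\|\n\phi-\n\psi\|_{L^1(B)}$. With constants depending also on $\Lambda$, we have
\begin{equation}\label{eq:size}
m_\phi\sim\|\n\phi\|_{L^1(B)}\sim[\n\phi]_B\,,
\end{equation}
and the following statements hold.
\begin{enumerate}
\item $\n\phi-\n\psi=\ell_\phi^{-4}\ell_\psi^{-4}P$, where $P$ is a polynomial of degree at most $6$ whose coefficients are bounded by $Ce$.
\item For every $\eta>0$ there is $L=L(n,\Lambda,\eta)$ such that, if $m_\phi>Le$, then the spherical distance between $a_\phi$ and $a_\psi$ is less than $\eta$.
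\end{enumerate}
\end{lemma}

\begin{proof}
On $B$ we have $\ell_\phi^{-2}\geq c$. Moreover, $\ell_\phi^{-2}\leq C|x-a_\phi|^{-2}$ there if $|a_\phi|\leq2\Lambda$, and $\ell_\phi^{-2}\leq C$ otherwise. This gives \eqref{eq:size}. The function $P:=\ell_\phi^4\ell_\psi^4(\n\phi-\n\psi)$ is a polynomial of degree at most $6$ with $\|P\|_{L^1(B)}\leq Ce$, which gives (i).

If (ii) fails, there are sequences with $m_{\phi_k}=1$ and $e_k\to0$ whose poles converge to two distinct points $a,a'$. By \eqref{eq:size} we may assume that $m_{\psi_k}\to m\in(0,\infty)$, and also that the balls converge. The functions $\ell,\ell'$ associated with $a,a'$ then satisfy $m\ell^2=(\ell')^2$ on a ball. Both sides are polynomials, so they agree on $\R^n$. Comparing their zero sets we get $a=a'$, a contradiction.
\end{proof}

By (i) and scaling, if $B$ has radius $r$ and $\phi,\psi\in\M(2B)$, then
\begin{equation}\label{eq:second}
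r\,\|\n^2\phi-\n^2\psi\|_{L^\infty(B)}\leq C\fint_B|\n\phi-\n\psi|\,.
\end{equation}

\begin{lemma}[Patching]\label{lem:patch}
Let $B^1,\dots,B^N$ be balls of equal radius such that $\bigcup_i\frac12B^i$ is connected, and let $V:=\bigcup_iB^i$. Suppose that $\phi_i\in\M(2B^i)$ and $\|\n u-\n\phi_i\|_{L^p(B^i)}\leq e$ for all $i$. Then there is $\phi\in\M(V)$ with
\[
\|\n u-\n\phi\|_{L^p(V)}\leq C(n,p,N)\,e\,.
\]
\end{lemma}

\begin{proof}
We may assume that $B^1=B_1$, and we let all constants depend on $N$. Call $i,j$ adjacent if $\frac12B^i$ meets $\frac12B^j$. In that case $B^i\cap B^j$ contains a ball of radius $\frac12$, on which $\n\phi_i-\n\phi_j$ has $L^1$-norm at most $Ce$. By \eqref{eq:size} and connectedness, $m_{\phi_i}\leq C(m_{\phi_j}+e)$ for all $i,j$.

By Lemma \ref{lem:compare}(ii) we can fix $L$ with the following property: if $m_{\phi_j}>Le$ for all $j$, then the poles are so close to one another that, since $a_{\phi_i}\notin2B^i$, none of them lies in $\bigcup_i\frac32B^i$. In this case Lemma \ref{lem:compare}(i) gives $|\n\phi_i-\n\phi_j|\leq Ce$ on $V$ for adjacent indices, hence for all indices, and we take $\phi:=\phi_1$.

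If instead $m_{\phi_j}\leq Le$ for some $j$, then $m_{\phi_i}\leq Ce$ for all $i$. Thus $|\n\phi_i|\leq Ce$ on $B^i$, and we take $\phi:=0$.
\end{proof}

The next lemma is only needed at the boundary.

\begin{lemma}\label{lem:weak}
Let $B'\subset B$ be balls whose radii have ratio at least $1/\Lambda$, and let $\phi,\psi\in\M$ satisfy $[\n\phi-\n\psi]_{B'}\leq e$. Then, with $C=C(n,\Lambda)$:
\begin{enumerate}
\item if $a_\phi\notin2B$, then $[\n\phi-\n\psi]_B\leq Ce$;
\item if $a_\phi\in\frac12B$, then $[\n\phi-\n\psi]_B\leq Ce$ or $[\n\phi-\n\psi]_{\R^n\setminus B}\leq Ce$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $B=B_1$. By Lemma \ref{lem:compare}(ii) there is $L$ such that, if $m_\phi>Le$, then $a_\psi\notin B_{3/2}$ in case (i) and $a_\psi\in B_{3/4}$ in case (ii). Lemma \ref{lem:compare}(i) then bounds $|\n\phi-\n\psi|$ by $Ce$ on $B$ in the first case, and by $Ce|x|^{-2}$ outside $B$ in the second. If $m_\phi\leq Le$, then \eqref{eq:size} gives $m_\psi\leq Ce$ and $[\n\phi]_B+[\n\psi]_B\leq Ce$.
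\end{proof}

\subsection{Conformal matrices}
The $n$-homogeneous function $|A|^n-n^{n/2}\det A$ is locally Lipschitz and vanishes exactly on $\CO$. By the quantitative arithmetic mean-geometric mean inequality, it is at least $c\,d(A)^2$ when $|A|=1$. Together with Young's inequality, this gives
\begin{equation}\label{eq:det}
\begin{gathered}
c\,d(A)^n\leq|A|^n-n^{n/2}\det A\leq C|A|^{n-1}d(A)\,,\\
|A|^n\leq2n^{n/2}\det A+Cd(A)^n\,.
\end{gathered}
\end{equation}
The tangent space to $\CO$ at $I_n$ is the kernel of $\E$, so $d(I_n+Z)=|\E Z|+O(|Z|^2)$. Right multiplication by $G\in\CO\setminus\{0\}$ is a similarity of $\R^{n\times n}$ which preserves the cone. Hence, for such $G$ and all $Z$,
\begin{equation}\label{eq:linear}
|\E(ZG^{-1})\,G|\leq d(G+Z)+C\min\{|Z|,|Z|^2/|G|\}\,.
\end{equation}

\subsection{Classical tools}
We use the following four results.

\smallskip
\noindent\emph{Lipschitz truncation} \cite[Proposition A.1]{FJM}. Let $U$ be a ball, $1<s<\infty$, $v\in W^{1,s}(U;\R^n)$ and $\lambda>0$. There is a map $v^\lambda$ with $|\n v^\lambda|\leq C\lambda$ and
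\begin{equation}\label{eq:trunc}
\lambda^s|\{v^\lambda\neq v\}|+\int_U|\n v^\lambda-\n v|^s\leq C\int_{\{|\n v|>\lambda\}}|\n v|^s\,.
\end{equation}
The same construction applies to the torus $U=\T^n:=\R^n/\mathbb Z^n$.

\smallskip
\noindent\emph{Decomposition lemma} \cite[Lemma 1.2]{FMP}. A bounded sequence in $W^{1,n}$ of a ball has a subsequence which can be modified, on sets of measure tending to zero, so that the $n$-th powers of the gradients become equi-integrable.

\smallskip
\noindent\emph{Trace-free Korn inequality} \cite[Chapter 3]{Res}. The solutions of $\E\n X=0$ form a finite-dimensional space $\mathcal K$ of polynomial vector fields, whose flows consist of M\"obius transformations. On a ball $B$, and for $1<s<\infty$,
\begin{equation}\label{eq:korn}
\min_{X\in\mathcal K}\|w-X\|_{W^{1,s}(B)}\leq C(s,B)\|\E\n w\|_{L^s(B)}\,.
\end{equation}

\smallskip
\noindent\emph{Maximal inequalities} \cite{FS}. Set
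\[
f^\#(x):=\sup_{r>0}\inf_A\fint_{B_r(x)}|f-A|\,,\qquad M_qf(x):=\sup_{r>0}\Big(\fint_{B_r(x)}|f|^q\Big)^{1/q}.
\]
If $1\leq q<p<\infty$ and $f\in L^p(\R^n)$, then $\|f\|_{L^p}\leq C\|f^\#\|_{L^p}$ and $\|M_qf\|_{L^p}\leq C\|f\|_{L^p}$.

\section{Coercivity and compactness above the exponent $n/2$}\label{sec:coercive}

In this section we fix $q\in(n/2,n)$ and set $\Phi(t):=\min\{t^n,t^q\}$.

\begin{proposition}\label{prop:coercive}
Every compactly supported $v\in W^{1,q}(\R^n;\R^n)$ satisfies
\[
\int_{\R^n}\Phi(|\n v|)\leq C\int_{\R^n}\Phi(d(\n v))\,.
\]
\end{proposition}

\subsection{Algebraic inequalities}
We will truncate gradients with respect to the convex, positively homogeneous function
\[
\gamma(A):=\frac1n\max_{Q\in\Om}Q:A\,.
\]
Let $s_1\geq\dots\geq s_{n-1}\geq|s_n|$ be the singular values of $A$, with the sign of $s_n$ chosen so that $s_1\cdots s_n=-\det A$. Then $n\gamma(A)=s_1+\dots+s_n$, which is at least $s_1$ because $n\geq3$. Therefore
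\begin{equation}\label{eq:gamma}
n^{1/2}\gamma(A)\leq|A|\leq n^{3/2}\gamma(A)\,,\qquad\gamma(\lambda R)=\tfrac{n-2}n\lambda\quad\text{for }\lambda\geq0,\ R\in\SO\,.
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $\alpha:=3n-4$.
\begin{enumerate}
\item If $\beta\geq\frac n2-2$ and $\gamma(A)=t>0$, then
\[
-\alpha t^{2-n}\det A\leq(\alpha-n\beta)t^2+\beta|A|^2\,.
\]
\item If $A\in\CO$ and $\gamma(A)\leq1$, then
\[
T(A):=\frac{\alpha+2n}q-n-\frac\alpha{n-q}\det A+|A|^2-n^2(1-\gamma(A))_+^2<0\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By homogeneity we take $t=1$, so that $\sum_is_i=n$ and $|A|^2\geq n$. For $n\geq4$ we have $\beta\geq0$, and the claim follows from $s_1\cdots s_n\leq1$.

For $n=3$ it suffices to treat $\beta=-\frac12$. With $\sigma_2:=s_1s_2+s_1s_3+s_2s_3$ and $\sigma_3:=s_1s_2s_3$ we have $|A|^2=9-2\sigma_2$, and the claim reads $5\sigma_3-\sigma_2\leq2$. If $s_3\geq0$, this follows from $\sigma_3\leq1$ and $\sigma_2\geq3\sigma_3^{2/3}\geq3\sigma_3$. If $s_3<0$, then $s_2+s_3\geq0$ and $s_1\geq1$ give $\sigma_2\geq s_2s_3\geq5\sigma_3$.

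(ii) Let $A=\lambda R$. Since $\frac1q<\frac2n<\frac1{n-q}$, we have
\[
T(A)<T_*(\lambda):=\frac{2\alpha}n(1-\lambda^n)+4-n+n\lambda^2-\big(n-(n-2)\lambda\big)^2\,.
\]
The choice of $\alpha$ gives $T_*(1)=T_*'(1)=0$. For $n\geq4$ we have $n\leq(n-2)^2$, so $T_*$ is concave on $[0,\infty)$. For $n=3$ we have $T_*(\lambda)=-\frac23(\lambda-1)^2(5\lambda+7)$. In both cases $T_*\leq0$.
\end{proof}

\subsection{Truncation by obstacle problems}
In this subsection and the next, a \emph{gradient} is a field $\n v$ with $v\in W^{1,2}(\T^n;\R^n)$. Integrals without a domain are taken over $\T^n$, and pointwise statements hold almost everywhere.

\begin{lemma}\label{lem:one}
Given a gradient $Y$, a matrix $Q\in\Om$ and $t>0$, there are a gradient $Y'$ and a measurable set $E$ such that $Y'=Y$ outside $E$, $Q:Y'\leq nt$ with equality on $E$, and
\begin{equation}\label{eq:energy}
\int|Y'|^2+\int_E(nt-Q:Y)^2=\int|Y|^2\,.
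\end{equation}
\end{lemma}

\begin{proof}
The function $f:=nt-Q:Y$ has mean $nt>0$. We first find $\omega\in W^{2,2}(\T^n)$ with
\begin{equation}\label{eq:obstacle}
\omega\geq0\,,\qquad\Delta\omega\leq f\,,\qquad\omega\,(f-\Delta\omega)=0\,.
\end{equation}
Write $\omega^-:=\max\{-\omega,0\}$. Since $\int f>0$, the functional
\[
\int\tfrac12|\n\omega|^2+f\omega+\tfrac1{2\e}(\omega^-)^2
\]
has a minimizer $\omega_\e$ in $W^{1,2}(\T^n)$, and it solves $\Delta\omega_\e+\omega_\e^-/\e=f$. As $\int\omega_\e^-\Delta\omega_\e=\int|\n\omega_\e^-|^2\geq0$, both $\Delta\omega_\e$ and $\omega_\e^-/\e$ have $L^2$-norm at most $\|f\|_{L^2}$. In particular the mean of $\omega_\e$ is bounded below as $\e\to0$. It is also bounded above, because the minimum is nonpositive and $\int f>0$. A subsequence thus converges weakly in $W^{2,2}$. Its limit satisfies \eqref{eq:obstacle}, since $\int\omega_\e(f-\Delta\omega_\e)=-\e^{-1}\int(\omega_\e^-)^2\to0$.

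Set $E:=\{\omega>0\}$ and $Y':=Y+Q\n^2\omega$, which is a gradient. We have $\n^2\omega=0$ outside $E$ and $Q:Y'=Q:Y+\Delta\omega$, so the pointwise claims hold. Since $Q^tY'$ is a gradient, integration by parts gives
\[
\int Y':Q\n^2\omega=\int(Q:Y')\Delta\omega=nt\int\Delta\omega=0\,.
\]
Hence $\int|Y|^2-\int|Y'|^2=\int|\n^2\omega|^2=\int(\Delta\omega)^2=\int_Ef^2$.
\end{proof}

\begin{lemma}\label{lem:all}
Given a gradient $Y$ and $t,\eta>0$, there are a gradient $Y'$ and a measurable set $E$ such that $Y'=Y$ outside $E$, $\gamma(Y')\geq t$ on $E$, and
\[
\|(\gamma(Y')-t)_+\|_{L^2}\leq\eta\,,\qquad\int|Y'|^2+n^2\int_E(t-\gamma(Y))_+^2\leq\int|Y|^2\,.
\]
\end{lemma}

\begin{proof}
Let $Y^0:=Y$. Given $Y^i$, choose $Q_i\in\Om$ maximizing $\int(Q:Y^i-nt)_+^2$, and apply Lemma \ref{lem:one} with this matrix to obtain $Y^{i+1}$ and $E^i$. Since $\{Q_i:Y^i>nt\}\subset E^i$, identity \eqref{eq:energy} shows that these maxima are summable, so they tend to zero. If $\mathcal Q$ is a finite $\e$-net in $\Om$, then
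\[
n(\gamma(Y^i)-t)_+\leq\sum_{Q\in\mathcal Q}(Q:Y^i-nt)_++\e|Y^i|\,.
\]
As $(Y^i)$ is bounded in $L^2$, it follows that $(\gamma(Y^i)-t)_+\to0$ in $L^2$.

We take $Y':=Y^I$ and $E:=\bigcup_{i<I}E^i$, with $I$ large. Let $x\in E$. For the last $i<I$ with $x\in E^i$ we have $Q_i:Y'(x)=nt$, and so $\gamma(Y'(x))\geq t$. For the first such $i$ we have $Y^i(x)=Y(x)$, and so
\[
(nt-Q_i:Y^i(x))^2\geq n^2(t-\gamma(Y(x)))_+^2\,.
\]
Summing \eqref{eq:energy} over $i<I$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coercive}}
By approximation and scaling we may assume that $v$ is smooth and supported in $(0,1)^n$, and regard $F:=\n v$ as a bounded gradient on $\T^n$.

\step{0. Choice of the levels}
For $h>0$ let $\theta:=\exp h$, and define
\begin{gather*}
\beta:=\frac{1-\theta^{2-q}}h\,,\qquad\mu:=\frac h{1-\theta^{-q}}\,,\qquad\kappa:=\frac h{1-\theta^{q-n}}\,,\\
\sigma:=(\alpha-n\beta)\mu\theta^{-q}+n\theta^{2-q}\,,\\
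T_h(A):=(\alpha-n\beta)\mu-\alpha\kappa\theta^{q-n}\det A+|A|^2-n^2(1-\gamma(A))_+^2\,.
\end{gather*}
As $h\to0$ we have $\beta\to q-2$, $\mu\to1/q$ and $\kappa\to1/(n-q)$. Hence $\sigma\to(\alpha+2n)/q$, and $T_h\to T$ locally uniformly. By Lemma \ref{lem:algebra}(ii) there are $c,C$ such that $T\leq-2c+Cd^n$ on the compact set $\{\gamma\leq1\}$. We can therefore fix $h=h(n,q)$ so that
\begin{equation}\label{eq:choice}
\beta\geq\tfrac n2-2\,,\qquad\sigma\geq0\,,\qquad T_h(A)\leq-c+Cd(A)^n\quad\text{if }\gamma(A)\leq\theta^2\,.
\end{equation}
Let $t_j:=\theta^j$ for $j\geq0$, and take $N\geq1$ with $\gamma(F)\leq t_N$.

\step{1. Successive truncations}
Let $\eta>0$. Below, $o(1)$ denotes a quantity which vanishes as $\eta\to0$, with $F$ and $N$ fixed. For $j\geq N$ set $Y_j:=F$ and $U_j:=\emptyset$. For $j=N-1,\dots,0$, apply Lemma \ref{lem:all} to $Y_{j+1}$ at level $t_j$, call the outcome $Y_j$ and $E_j$, and set $U_j:=U_{j+1}\cup E_j$. By induction,
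\begin{equation}\label{eq:Yj}
Y_j=F\ \text{ on }U_j^c\,,\qquad\gamma(Y_j)\geq t_j\ \text{ on }U_j\,,\qquad\|(\gamma(Y_j)-t_j)_+\|_{L^2}\leq\eta\,.
\end{equation}
Define $\tau:=t_j$ on $U_j\setminus U_{j+1}$, and set
\[
g:=|F|^2-n^2(\tau-\gamma(F))_+^2\ \text{ on }U_0\,,\qquad e_j:=\int_{U_j}|Y_j|^2\,.
\]
Since $Y_{j+1}=F$ on $U_j\setminus U_{j+1}\subset E_j$, the energy inequality of Lemma \ref{lem:all} gives
\[
e_j-e_{j+1}\leq\int_{U_j\setminus U_{j+1}}g\,.
\]
We multiply by $t_j^{q-2}$ and sum by parts. As $e_0\geq n|U_0|$ by \eqref{eq:gamma} and \eqref{eq:Yj}, we obtain
\begin{equation}\label{eq:sumenergy}
h\beta\sum_{j\geq0}t_j^{q-2}e_j+n\theta^{2-q}|U_0|\leq\int_{U_0}\tau^{q-2}g\,.
\end{equation}

\step{2. The Jacobian at each level}
We claim that, for $0\leq j<N$,
\begin{equation}\label{eq:level}
\alpha t_j^{2-n}\int_{U_j^c}\det F\leq(\alpha-n\beta)t_j^2|U_j|+\beta e_j+o(1)\,.
\end{equation}
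Where $|Y_j|>2n^{3/2}t_j$, we have $|Y_j|\leq C(\gamma(Y_j)-t_j)$ by \eqref{eq:gamma}. So \eqref{eq:trunc} and \eqref{eq:Yj} provide a gradient $Z$ with $|Z|\leq Ct_j$ and $\|Z-Y_j\|_{L^2}\leq C\eta$. Since $\int\det Z=0$, and $Z$ and $F$ are bounded independently of $\eta$,
\[
\int_{U_j^c}\det F=-\int_{U_j}\det Z+o(1)\,.
\]
Moreover $\|\gamma(Z)-t_j\|_{L^2(U_j)}=o(1)$ and $\int_{U_j}|Z|^2=e_j+o(1)$. By continuity and the bound on $Z$, the inequality of Lemma \ref{lem:algebra}(i) with $A=Z$ and $t=t_j$ holds up to an error which is $o(1)$ in $L^1(U_j)$. This proves \eqref{eq:level}. For $j\geq N$, \eqref{eq:level} holds without the error term, because both sides vanish.

\step{3. Summation}
For $x\in U_0$ we have
\[
h\sum_{j:\,x\in U_j}t_j^q=\mu\big(\tau(x)^q-\theta^{-q}\big)\,,\qquad h\sum_{j:\,x\notin U_j}t_j^{q-n}=\kappa\theta^{q-n}\tau(x)^{q-n}\,,
\]
while for $x\notin U_0$ the second expression equals $\kappa$. We multiply \eqref{eq:level} by $ht_j^{q-2}$, sum over $j\geq0$ and use \eqref{eq:sumenergy}. The result is
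\begin{equation}\label{eq:sum}
\alpha\kappa\int_{U_0^c}\det F+\sigma|U_0|\leq\int_{U_0}\tau^q\,T_h(F/\tau)+o(1)\,.
\end{equation}
Recall that $F=Y_{j+1}$ on $U_j\setminus U_{j+1}$ and $F=Y_0$ on $U_0^c$. By \eqref{eq:Yj}, outside a set of measure $o(1)$ we therefore have
\[
\gamma(F)\leq\theta^2\tau\ \text{ on }U_0\,,\qquad\gamma(F)\leq\theta\ \text{ on }U_0^c\,.
\]
The exceptional set contributes $o(1)$ to all the integrals, because $F$ is bounded and $1\leq\tau\leq t_N$. Inserting \eqref{eq:choice} and \eqref{eq:det} in \eqref{eq:sum}, we find
\[
\int_{U_0^c}|F|^n+\int_{U_0}\tau^q\leq C\int_{U_0^c}d(F)^n+C\int_{U_0}\tau^{q-n}d(F)^n+o(1)\,.
\]
Off the exceptional set, $d(F)\leq|F|\leq C$ on $U_0^c$, while $d(F)\leq|F|\leq C\tau$ and $\tau\geq1$ on $U_0$. There the integrands on the left are at least $c\,\Phi(|F|)$, and those on the right are at most $C\Phi(d(F))$. Letting $\eta\to0$ finishes the proof.\qed

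\subsection{Compactness}

\begin{lemma}[Compactness]\label{lem:compact}
Let $(u_k)$ be bounded in $W^{1,q}(B_1;\R^n)$, with $d(\n u_k)\to0$ in $L^q(B_1)$. Then there is $\phi\in\M(B_1)$ such that, along a subsequence, $\n u_k\to\n\phi$ in $L^1_{\rm loc}(B_1)$.
\end{lemma}

\begin{proof}
We may assume that $u_k\rightharpoonup u$ in $W^{1,q}(B_1)$. Fix $r<1$ and a cut-off $\zeta\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_r$. The maps $v_k:=\zeta u_k$ satisfy $d(\n v_k)\leq d(\n u_k)+C_r|u_k|$, and $(u_k)$ is bounded in $L^n(B_1)$ because $q>n/2$. Choose $\lambda_k\to\infty$ so slowly that $\lambda_k^{n-q}\int_{B_1}d(\n u_k)^q$ stays bounded. Proposition \ref{prop:coercive}, applied to $v_k/\lambda_k$, gives
\[
\sup_k\int_{B_1}\min\big\{|\n v_k|^n,\lambda_k^{n-q}|\n v_k|^q\big\}<\infty\,.
\]
By \eqref{eq:trunc} with $s=q$, the truncations $v_k^{\lambda_k}$ are bounded in $W^{1,n}(B_1)$ and differ from $v_k$ on sets of measure $O(\lambda_k^{-n})$. Along a subsequence, the decomposition lemma then provides maps $z_k$ with $|\{z_k\neq v_k\}|\to0$ and $|\n z_k|^n$ equi-integrable.

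On $B_r$ we thus have $z_k\rightharpoonup u$ in $W^{1,n}$ and $d(\n z_k)\to0$ in $L^n$. By the weak continuity of the Jacobian and equi-integrability, also $\det\n z_k\rightharpoonup\det\n u$ in $L^1(B_r)$. Now \eqref{eq:det} gives
\[
\int_{B_r}|\n u|^n\leq\lim_{k\to\infty}\int_{B_r}|\n z_k|^n=n^{n/2}\int_{B_r}\det\n u\leq\int_{B_r}|\n u|^n\,.
\]
Hence $d(\n u)=0$ on $B_r$ and $\n z_k\to\n u$ in $L^n(B_r)$. It follows that $\n u_k\to\n u$ in measure on $B_r$, and so in $L^1(B_r)$. We conclude by a diagonal argument as $r\to1$ and by Liouville's Theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Here we prove \eqref{eq:main}, the negative statement being left to Appendix \ref{app}. Fix $p>n/2$ and an exponent $q$ with $n/2<q<\min\{p,n\}$.

\step{1. Improving the approximation in $L^1$}
We claim that for every $\e>0$ there is $C_\e$ with the following property. For every ball $B$, every $u\in W^{1,q}(B;\R^n)$ and every $\phi\in\M(2B)$, there is $\psi\in\M(B)$ such that
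\begin{equation}\label{eq:improve}
\fint_{\frac12B}|\n u-\n\psi|\leq\e\Big(\fint_B|\n u-\n\phi|^q\Big)^{1/q}+C_\e\Big(\fint_Bd(\n u)^q\Big)^{1/q}.
\end{equation}

By scaling we take $B=B_1$. Suppose that $u_k,\phi_k$ violate \eqref{eq:improve} with $C_\e=k$, for every $\psi\in\M(B_1)$, and set $w_k:=u_k-\phi_k$. The choice $\psi=\phi_k$ shows that $k\|d(\n u_k)\|_{L^q}<C\|\n w_k\|_{L^q}$. Both $\M$ and $\CO$ are invariant under multiplication by positive numbers, so we may assume that $\fint_{B_1}|\n w_k|^q=1$. Adding constants to $\phi_k$ and $u_k$, we also arrange that $\phi_k(0)=0$ and $\fint_{B_1}w_k=0$. Then $d(\n u_k)\to0$ in $L^q(B_1)$, and
\begin{equation}\label{eq:contra}
\fint_{B_{1/2}}|\n u_k-\n\psi|>\e\qquad\text{for all }\psi\in\M(B_1)\,.
\end{equation}
Write $m_k:=m_{\phi_k}$, so that $|\n\phi_k|\sim m_k$ on $B_{3/2}$. If a subsequence of $(m_k)$ is bounded, then so is the corresponding subsequence of $(u_k)$ in $W^{1,q}(B_1)$, and Lemma \ref{lem:compact} contradicts \eqref{eq:contra}.

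Assume therefore that $m_k\to\infty$. Along a subsequence, $\chi_k:=\phi_k/m_k$ converges smoothly on $\overline B_{3/2}$ to a nonconstant M\"obius map $\chi$. In particular $\chi(B_1)$ is a ball. By \eqref{eq:linear} with $G=\n\phi_k$ and $Z=\n w_k$,
\[
\big|\E\big(\n w_k(\n\chi_k)^{-1}\big)\big|\leq Cd(\n u_k)+C\min\{|\n w_k|,|\n w_k|^2/m_k\}\,.
\]
The right-hand side is bounded in $L^q(B_1)$ and tends to zero in measure, hence in $L^s(B_1)$ for $1<s<q$. We may replace $\chi_k$ by $\chi$ on the left without affecting this convergence. Thus $\E\n(w_k\circ\chi^{-1})\to0$ in $L^s(\chi(B_1))$. By \eqref{eq:korn}, along a subsequence,
\[
w_k\to X\circ\chi\quad\text{in }W^{1,s}(B_1)\,,\qquad\text{for some }X\in\mathcal K\,.
\]
Let $\Theta_t$ be the flow of $X$, and set $\psi_k:=m_k\,\Theta_{1/m_k}\circ\chi_k$. As $t\to0$, $(\Theta_t-\mathrm{id})/t\to X$ in $C^1$ on compact sets. Hence $\psi_k\in\M(B_1)$ for large $k$, and $\psi_k-\phi_k\to X\circ\chi$ in $C^1(\overline B_1)$. So $\n u_k-\n\psi_k\to0$ in $L^1(B_1)$, which contradicts \eqref{eq:contra}.

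\step{2. A reverse H\"older inequality}
We show that, for every ball $B$, every $u\in W^{1,p}(B;\R^n)$ and every $\phi\in\M(2B)$,
\begin{equation}\label{eq:reverse}
\Big(\fint_{\frac12B}|\n u-\n\phi|^p\Big)^{1/p}\leq C\fint_B|\n u-\n\phi|+C\Big(\fint_Bd(\n u)^p\Big)^{1/p}.
\end{equation}
Take $B=B_1$, and extend $W:=\n u-\n\phi$ and $D:=d(\n u)$ by zero outside $B_1$. Let $K\geq2$ be a constant to be chosen.

Let $B'$ be a ball with $KB'\subset B_1$, so that $2KB'\subset B_2$. Step 1 on $KB'$, with $\e=K^{-n-1}$, provides $\psi\in\M(KB')$. Set $H:=\n\psi-\n\phi$. By \eqref{eq:second}, the oscillation of $H$ on $B'$ is at most $\frac CK\fint_{\frac K2B'}|H|$. Therefore
\begin{align}\label{eq:osc}
\begin{split}
\inf_A\fint_{B'}|W-A|&\leq CK^n\fint_{\frac K2B'}|W-H|+\frac CK\fint_{\frac K2B'}|W|\\
&\leq\frac CK\Big(\fint_{KB'}|W|^q\Big)^{1/q}+C_K\Big(\fint_{KB'}D^q\Big)^{1/q}.
\end{split}
\end{align}

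Now let $\rho(x):=(1-|x|)_+$ and $f:=\rho^nW\in L^p(\R^n)$, and consider any ball $B'=B_r(x)$. If $K^2r\leq\rho(x)$, then $KB'\subset B_1$, and on $KB'$ we have $\rho\geq\rho(x)/2$ and $|\rho^n-\rho(x)^n|\leq\frac CK\rho^n$. Multiplying \eqref{eq:osc} by $\rho(x)^n$, we get
\[
\inf_A\fint_{B'}|f-A|\leq\frac CKM_qf(x)+C_KM_qD(x)\,.
\]
If $K^2r>\rho(x)$, then $\rho\leq\min\{1,2K^2r\}$ on $B'$, and $f$ vanishes on $B'$ unless $r>|x|-1$. Hence $\fint_{B'}|f|\leq C_K(1+|x|)^{-n}\|W\|_{L^1}$. Altogether,
\[
f^\#\leq\frac CKM_qf+C_KM_qD+C_K(1+|x|)^{-n}\|W\|_{L^1}\,.
\]
Since $q<p$, the maximal inequalities give
\[
\|f\|_{L^p}\leq\frac CK\|f\|_{L^p}+C_K\|D\|_{L^p}+C_K\|W\|_{L^1}\,.
\]
For $K$ large the first term on the right is absorbed, and \eqref{eq:reverse} follows.

\step{3. Absorption of the excess}
Let $u\in W^{1,p}(\Omega;\R^n)$ and $\delta:=\|d(\n u)\|_{L^p(\Omega)}$. Given a ball $B\subset\Omega$ and $\phi\in\M(2B)$, take $\psi\in\M(B)$ from Step 1 and apply \eqref{eq:reverse} to $\psi$ on $\frac12B$. Using H\"older's inequality, taking the infimum over $\phi$ and renaming $\e$, we obtain \eqref{eq:decay}. Set
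\[
S:=\sup\{\Ex(B):\ 3B\subset\Omega\}\,.
\]
Comparison with a constant map shows that $S\leq\|\n u\|_{L^p(\Omega)}<\infty$.

Let $B$ have radius $r$, with $3B\subset\Omega$. Choose at most $N(n)$ balls $B^i$ of radius $r/12$, centred in $2B$, such that the balls $\frac12B^i$ cover $2B$. Then $12B^i\subset\Omega$, so $\Ex(4B^i)\leq S$. The map provided by Lemma \ref{lem:patch} for these balls has no pole in $2B$. Hence, by \eqref{eq:decay},
\[
\Ex(B)\leq C\max_i\Ex(B^i)\leq C\e S+C_\e\delta\,.
\]
Taking the supremum over $B$ and choosing $\e$ small, we conclude that $S\leq C\delta$.

\step{4. From balls to subdomains}
Let $r:=\frac13\dist(\Omega';\partial\Omega)$. Choose balls $B^i$ of radius $r$, centred in $\Omega'$, such that the balls $\frac12B^i$ cover $\Omega'$. Their number can be bounded in terms of $n$ and $\diam\Omega'/r$. The union $\bigcup_i\frac12B^i$ is connected because $\Omega'$ is. By Step 3, $\Ex(B^i)\leq C\delta$ for all $i$, and Lemma \ref{lem:patch} gives \eqref{eq:main}.\qed

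\section{Proofs of Theorem \ref{thm:global} and Corollary \ref{cor:sphere}}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:global}}
Here constants may depend on $\Omega$. We write $\rho:=\dist(\cdot\,;\partial\Omega)$ and $\Omega(x,r):=\Omega\cap B_r(x)$. Since $\Omega$ is a bounded Lipschitz domain, there is $\Lambda\geq2$ such that, for all $x\in\Omega$ and $0<s\leq r\leq\diam\Omega$:
\begin{enumerate}[label=(\alph*)]
\item $\Omega(x,r)$ contains a ball of radius $r/\Lambda$ on which $\rho\geq r/\Lambda$;
\item the set $\Omega(x,2r)\cap\{\rho\geq s\}$ lies in a single connected component of $\Omega(x,\Lambda r)\cap\{\rho>s/\Lambda\}$;
\item an $s$-separated subset of $\Omega(x,r)\cap\{\rho<s\}$ has at most $\Lambda(r/s)^{n-1}$ points.
\end{enumerate}
Fix $\e>0$, let $f:=d(\n u)+\e(1+|\n u|)$, and define
\[
\mathcal N(x,r):=\inf_{\phi\in\M}[\n u-\n\phi]_{\Omega(x,r)}\,,\qquad\nu(x,r):=r^{2-\frac np}\|f\|_{L^p(\Omega(x,2\Lambda r))}\,.
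\]
Let $S$ be the supremum of $\mathcal N(x,r)/\nu(x,r)$ over $x\in\Omega$ and $0<r\leq\diam\Omega$. The choice $\phi=0$ shows that $S\leq C/\e$. It suffices to bound $S$ independently of $\e$ and $u$, since \eqref{eq:global} then follows by taking $r=\diam\Omega$ and $\e\to0$.

Fix $x$ and $r$, write $\nu:=\nu(x,r)$, and let $\theta\in(0,\frac1{12})$. Only the constants $C_\theta$ will depend on $\theta$.

\step{1. The interior and the boundary layer}
Let $\Gamma$ be the component given by (b) for $s=\theta r/\Lambda$. We apply Theorem \ref{thm:main} to $\Gamma$ and its $\theta r/\Lambda^2$-neighbourhood, which lies in $\Omega(x,2\Lambda r)$. This gives $\phi\in\M$ with
\begin{equation}\label{eq:interior}
[\n u-\n\phi]_\Gamma\leq C_\theta\nu\,.
\end{equation}
Let $\{y_i\}$ be a maximal $\theta r$-separated subset of $\Omega(x,r)\cap\{\rho<\theta r\}$. Then $\Gamma$ and the sets $\Omega(y_i,\theta r)$ cover $\Omega(x,r)$.

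Set $\nu_i:=\nu(y_i,6\theta r)$, which is at least $\nu(y_i,\theta r)$. The sets $\Omega(y_i,12\Lambda\theta r)$ lie in $\Omega(x,2\Lambda r)$, and their overlap is bounded independently of $\theta$. By H\"older's inequality and (c),
\begin{equation}\label{eq:gain}
\sum_i\nu_i^{n/2}\leq C\big(\theta^n\cdot\theta^{1-n}\big)^{1-\frac n{2p}}\nu^{n/2}=C\theta^{1-\frac n{2p}}\nu^{n/2}\,.
\end{equation}
For $s\in\{\theta r,6\theta r\}$, the definition of $S$ provides $\psi_{i,s}\in\M$ with
\begin{equation}\label{eq:small}
[\n u-\n\psi_{i,s}]_{\Omega(y_i,s)}\leq(S+1)\nu_i\,.
\end{equation}
The ball $B'\subset\Omega(y_i,s)$ given by (a) lies in $\Gamma$. So \eqref{eq:interior} and \eqref{eq:small} yield
\begin{equation}\label{eq:cork}
[\n\phi-\n\psi_{i,s}]_{B'}\leq2e_i\,,\qquad e_i:=(S+1)\nu_i+C_\theta\nu\,.
\end{equation}
By \eqref{eq:gain} and (c), the quantity $e:=C_\theta\nu+\big(\sum_ie_i^{n/2}\big)^{2/n}$ satisfies, with a new $C_\theta$,
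\begin{equation}\label{eq:e}
e\leq\big(C\theta^{\frac2n-\frac1p}S+C_\theta\big)\nu\,.
\end{equation}

\step{2. Correcting the pole}
We claim that $\mathcal N(x,r)\leq Ce$. Whenever $a_\phi\notin B_{2\theta r}(y_i)$, Lemma \ref{lem:weak}(i), together with \eqref{eq:small} and \eqref{eq:cork} for $s=\theta r$, gives
\[
[\n u-\n\phi]_{\Omega(y_i,\theta r)}\leq Ce_i\,.
\]
If this applies to every $i$, the claim follows from \eqref{eq:interior} and subadditivity.

Otherwise $a_\phi\in B_{2\theta r}(y_j)$ for some $j$. Let $B:=B_{6\theta r}(y_j)$ and $\psi:=\psi_{j,6\theta r}$. Then $a_\phi\in\frac12B$, and $B$ contains $B_{\theta r}(y_i)$ for every $i$ with $a_\phi\in B_{2\theta r}(y_i)$. Hence
\[
[\n u-\n\phi]_{\Omega(x,r)\setminus B}\leq Ce\,,\qquad[\n u-\n\psi]_{\Omega\cap B}\leq e\,.
\]
By \eqref{eq:cork} and Lemma \ref{lem:weak}(ii), we have $[\n\phi-\n\psi]_B\leq Ce$ or $[\n\phi-\n\psi]_{\R^n\setminus B}\leq Ce$. In the first case the claim holds with the map $\phi$, and in the second with the map $\psi$.

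Combining the claim with \eqref{eq:e}, we get $S\leq C\theta^{\frac2n-\frac1p}S+C_\theta$. As $p>n/2$ and $S<\infty$, a small choice of $\theta$ gives the desired bound.\qed

\subsection{Proof of Corollary \ref{cor:sphere}}
Suppose that $u_k$ violates \eqref{eq:sphere} with constant $k$, and set $D_k:=\int_{\S^n}d(\n_Tu_k)^n$. Since $\deg u_k=1$, \eqref{eq:det} gives $\int|\n_Tu_k|^n\leq C(1+D_k)$. This forces $D_k\to0$, and then $\delta_n(u_k)\to0$, again by \eqref{eq:det}.

By \cite[Lemmas 2.4 and 2.5]{GLZ1}, degree-one maps with vanishing deficit converge to the identity strongly in $W^{1,n}$, up to a subsequence, precomposition with M\"obius maps and a rotation of the target. Both sides of \eqref{eq:sphere} are invariant under these operations, so we assume that $u_k\to\mathrm{id}$ in $W^{1,n}$.

Let $\sigma\colon\S^n\to\R^n\cup\{\infty\}$ be an orientation-preserving stereographic projection. Set $v_k:=u_k\circ\sigma^{-1}$ and $K:=\sigma^{-1}(\overline B_4)$. By Fubini's theorem and Morrey's inequality on spheres, for large $k$ there is $r_k\in(2,3)$ with $v_k(\partial B_{r_k})\subset K$. Let $E_k:=B_{r_k}\cap\{v_k\notin K\}$, so that $|E_k|\to0$.

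The integral of the Jacobian of $v_k$ over $E_k$ is an integer multiple of $\mathcal H^n(\S^n\setminus K)$. To see this, extend $v_k|_{B_{r_k}}$ to $\R^n\cup\{\infty\}$ by a $K$-valued map of finite $n$-energy and apply the degree formula \cite{BN}. This integral also tends to zero, so it vanishes for large $k$. By \eqref{eq:det},
\begin{equation}\label{eq:cap}
\int_{E_k}|\n v_k|^n\leq CD_k\,.
\end{equation}

Let $\Psi\colon\S^n\to\R^n$ be smooth and equal to $\sigma$ near $K$, and set $z_k:=\Psi\circ v_k$. By \eqref{eq:cap} and the conformality of $\sigma$, we have $\int_{B_2}d(\n z_k)^n\leq CD_k$. Theorem \ref{thm:main} and Poincar\'e's inequality give $\phi_k\in\M$ with
\[
\|z_k-\phi_k\|_{W^{1,n}(B_1)}^n\leq CD_k\,.
\]
Since $z_k\to\mathrm{id}$ in $W^{1,n}(B_1)$, Lemma \ref{lem:compare} shows that $\phi_k\to\mathrm{id}$ smoothly on compact sets. The last estimate therefore persists after composing $z_k$ and $\phi_k$ with $\sigma^{-1}$. On $B_1$, the map $v_k-\sigma^{-1}\circ z_k$ vanishes outside $E_k$, so it obeys the same estimate by \eqref{eq:cap} and Poincar\'e's inequality. Thus the M\"obius maps $\psi_k:=\sigma^{-1}\circ\phi_k\circ\sigma$ tend to the identity and satisfy
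\[
\|u_k-\psi_k\|_{W^{1,n}(\sigma^{-1}(B_1))}^n\leq CD_k\,.
\]

Cover $\S^n$ with finitely many hemispheres $\sigma^{-1}(B_1)$. For every nonempty open set $O\subset\S^n$, restriction is an immersion of the Lie group $\Mob(\S^n)$ into $L^n(O;\R^{n+1})$. Hence $\|\psi-\psi'\|_{C^1(\S^n)}\leq C_O\|\psi-\psi'\|_{L^n(O)}$ for $\psi,\psi'$ near the identity. Applying this on the overlaps, we see that any one of the maps $\psi_k$ satisfies $\int_{\S^n}|\n_Tu_k-\n_T\psi_k|^n\leq CD_k$. For large $k$ this is a contradiction.\qed

\appendix

\section{On the optimality of Theorems \ref{thm:main} and \ref{thm:global}}\label{app}

Fix $Q\in\Om$, and for $\e\geq0$ let $J_\e(x):=Qx/\max\{|x|,\e\}^2$. Note that $J_0\in\M$.

\begin{proposition}
\leavevmode
\begin{enumerate}
\item For $1\leq p\leq n/2$, estimate \eqref{eq:main} fails for all bounded domains $\Omega'\Subset\Omega$.
\item There are maps $u_\e\in C^\infty(\overline B_1;\R^n)$ such that $d(\n u_\e)$ is uniformly bounded and $\inf_{\phi\in\M}\|\n u_\e-\n\phi\|_{L^{n/2}(B_1)}\to\infty$ as $\e\to0$.
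\end{enumerate}
\end{proposition}

\begin{proof}
For $p<n/2$ we use the example of Iwaniec and Martin \cite{IM}. Fill $\Omega$, up to a null set, with disjoint balls $B_{r_j}(x_j)$, at least two of which lie in $\Omega'$. Set $u:=Qx_j+r_j^2J_0(\cdot-x_j)$ on $B_{r_j}(x_j)$. On each ball, $u-Qx$ has zero trace and $\int|\n u|^p\leq Cr_j^n$. Hence $u\in W^{1,p}(\Omega;\R^n)$, and $d(\n u)=0$ a.e. Since $\n u$ is unbounded near two points of $\Omega'$, it is not the gradient of an element of $\M$ there. The infimum in \eqref{eq:main}, being attained, is positive.

For $p=n/2$, take $a\neq a'$ in $\Omega'$ and set $u_\e:=J_\e(\cdot-a)+J_\e(\cdot-a')$. At every point, the gradient of at least one summand is bounded by a constant depending only on $n$ and $|a-a'|$. Thus, for small $\e$,
\[
d(\n u_\e)\leq C+C\e^{-2}\mathbf 1_{B_\e(a)\cup B_\e(a')}\,,
\]
which is bounded in $L^{n/2}(\Omega)$. The fields $\n u_\e$ are bounded in $L^1(\Omega)$, but their $L^{n/2}$-norms diverge on every neighbourhood of $a$ and of $a'$. Suppose that $\n u_\e-\n\phi_\e$ is bounded in $L^{n/2}(\Omega')$ along a sequence $\e\to0$, with $\phi_\e\in\M$. Then $(m_{\phi_\e})$ is bounded by \eqref{eq:size}. Along a subsequence the poles converge, so $(\n\phi_\e)$ is uniformly bounded near one of the points $a,a'$. This is a contradiction, and (i) is proved.

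For (ii), fix a unit vector $a$ and set
\[
u_\e(x):=J_0\big(x-(1+\e)a\big)+J_0\big(x+(1+\e)a\big)\,.
\]
Now $d(\n u_\e)\leq C$ on $B_1$, and $(\n u_\e)$ is bounded in $L^1(B_1)$. The $L^{n/2}$-norms of $\n u_\e$ diverge on $B_1\cap B_r(a)$ and on $B_1\cap B_r(-a)$ for every $r>0$. The same argument applies.
\end{proof}

\end{document}
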